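\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{open}[theorem]{Open Problem}
\numberwithin{equation}{section}

\title[The Scaling Limit of the Elastic Polymer]{Tracy--Widom Fluctuations and the Scaling Limit of the One-Dimensional Elastic Polymer at Every Temperature}
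\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Brownian directed polymer in one transverse dimension, in a Gaussian environment that is white in time and has a smooth, decreasing, compactly supported spatial covariance. This model has no known exact solution or explicit invariant measure. We prove that at every fixed temperature its free energy has Tracy--Widom fluctuations, and that its field of point-to-point free energies converges to the directed landscape. The normalization is by the standard deviation, which has order $n^{1/3}$ at length $n$. This is strong KPZ universality for the KPZ equation with spatially smooth noise of arbitrary strength. The main step is a homogenization theorem: the momentum that two polymers exchange before they first meet acts on macroscopic observables as a deterministic constant.
\end{abstract}

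\maketitle

\section{Introduction}

A directed polymer in a random environment pays elastic energy in order to visit favorable regions. The basic problem is to describe, for a long polymer, the fluctuations of its free energy and the distance that it wanders.

Ben Arous and Kivimae \cite{BK} recently studied this problem for a Gaussian environment which is independent in time and correlated in space. They send the transverse dimension $N$ to infinity before the length, and in this limit they confirm the wandering exponents predicted by M\'ezard and Parisi \cite{MP}. As they point out, at finite $N$ the exponent of a superdiffusive polymer had been found only for very special environments. They also ask about the fluctuations of the free energy, and about passing to the continuum polymer of Rovira and Tindel \cite{RT}.

For finite $N$, the one case with a complete prediction is $N=1$. Every polymer with short-range correlations, at every temperature, should belong to the Kardar--Parisi--Zhang class \cite{KPZ}. Its free energy should then have Tracy--Widom fluctuations, and its scaling limit should be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. This is known as the strong KPZ universality conjecture. We prove it for the polymer of Rovira and Tindel with a decreasing covariance of finite range. The proof requires neither a small parameter nor an explicit invariant measure.

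The argument is organized around one quantity. Gaussian integration by parts expresses spatial derivatives of the free energy through the momentum that two polymers exchange before they first meet. For white noise this momentum transfer is a constant, which is why Brownian motion is invariant \cite{GQ}. For smooth noise it is random, and it is generated at a single, very atypical, branching point, so no law of large numbers applies. We show that it nevertheless decouples from the macroscopic environment. It follows that every scaling limit preserves Brownian motion, and from this we identify the limit.

\subsection{Model}

Fix an inverse temperature $\beta>0$ and a non-zero $\rho\in C_c^\infty(\R)$ such that
\[Q(x)=\int_\R\rho(y)\rho(x+y)\,dy\quad\text{is non-increasing on }[0,\infty).\]
This holds, for example, if $\rho$ is even and non-increasing on $[0,\infty)$. Let $\xi$ be a white noise on $\R^2$. The energy of a path $X$ on a time interval $J=[s,t]$ is
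\[H_J(X)=\int_J\int_\R\rho(X_u-y)\,\xi(du,dy),\qquad \E H_J(X)H_J(X')=\int_JQ(X_u-X'_u)\,du.\]
Let $\mathbf E_{x,y}$ denote expectation over a standard Brownian bridge on $J$ from $x$ to $y$, and let $p_t$ be the heat kernel. We set
\[F(s,x;t,y)=\log\mathbf E_{x,y}\big[e^{\beta H_J(X)}\big],\qquad Z(s,x;t,y)=p_{t-s}(y-x)e^{F(s,x;t,y)},\]
and also write $F_J(x,y)$ and $Z_J(x,y)$. The polymer from $(s,x)$ to $(t,y)$ is the bridge reweighted by $e^{\beta H_J}$. We write $\<\cdot\>$ for the Gibbs expectation over one or several independent polymers in the same environment.

Formally, this is the massless continuum elastic polymer of \cite{BK} with $N=1$. Also, $h=\log Z(0,0;\cdot,\cdot)$ solves the KPZ equation $\partial_th=\frac12\partial_x^2h+\frac12(\partial_xh)^2+\beta\rho*\xi$.

\subsection{Results on the Free Energy}

Let $\mathrm{TW}_2$ and $\mathrm{TW}_1$ have the GUE and GOE Tracy--Widom laws. Define the energy and length scales
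\[a_n=\left(\frac{\Var\log Z(0,0;n,0)}{\Var\,\mathrm{TW}_2}\right)^{1/2},\qquad \ell_n=\sqrt{2na_n}.\]

\begin{theorem}[Tracy--Widom Fluctuations]\label{thm:TW}
For every $\beta>0$ there is $\mathsf f\in\R$ such that, as $n\to\infty$,
\[\frac{\log Z(0,0;n,0)-\mathsf fn}{a_n}\longrightarrow\mathrm{TW}_2\]
in law and with all moments. The ratio $a_n/n^{1/3}$ is slowly varying, and for large $n$ it is bounded between two positive constants.
\end{theorem}

This is a marginal of our main result. Let $\cD(s,x;t,y)$ be the directed landscape, normalized as in \cite{DOV}, so that $\cD(0,0;1,y)+y^2$ is the Airy$_2$ process.

\begin{theorem}[Convergence to the Directed Landscape]\label{thm:DL}
For every $\beta>0$, the field
\[a_n^{-1}\big(\log Z(ns,\ell_nx;nt,\ell_ny)-\mathsf fn(t-s)\big)\]
converges in law to $\cD(s,x;t,y)$, uniformly on compact subsets of $\{s<t\}$.
\end{theorem}

\subsection{Results on the Gibbs Measure}

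Let $\mathcal T$ be the maximizer of $\cD(0,0;1,\cdot)$, which is almost surely unique \cite{CH}.

\begin{corr}[The Polymer with a Free Endpoint]\label{cor:end}
Consider the polymer of length $n$ started at the origin, with partition function $Z_n=\int Z(0,0;n,y)dy$. Then $(\log Z_n-\mathsf fn)/a_n$ converges in law to $2^{-2/3}\mathrm{TW}_1$. The quenched law of $X_n/\ell_n$ converges in law to the point mass at $\mathcal T$, and
\[\E\<X_n^2\>\sim \E[\mathcal T^2]\,\ell_n^2\asymp n^{4/3}.\]
\end{corr}

The wandering exponent is thus $2/3$, in contrast with the value $1/2$ found in \cite{BK} for short-range correlations at $N=\infty$. Our argument leaves two questions open.

\begin{open}
Show that $a_n/n^{1/3}$ converges.
\end{open}

\begin{open}
Remove the assumption of compact support. We expect Theorem \ref{thm:DL} to hold for the exponential correlator of \cite{BK}, and for $Q(x)=(1+x^2)^{-\gamma}$ when $\gamma>1/4$.
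\end{open}

\subsection{History and Related Works}

For Gaussian polymers of this type, the lower bound $3/5$ on the wandering exponent is due to Petermann \cite{Pet} and to Bezerra, Tindel and Viens \cite{BTV}. The upper bound $3/4$ is due to M\'ejane \cite{Mej}. Lacoin \cite{Lac} extended both to correlated environments.

Tracy--Widom limits are known for exactly solvable polymers, including the white-noise KPZ equation \cite{ACQ} and the log-gamma polymer \cite{BCR}. The KPZ fixed point was constructed by Matetski, Quastel and Remenik \cite{MQR}. The white-noise equation converges to it \cite{QS,Vir} and to the directed landscape \cite{Wu}. Non-solvable models have been treated by comparison with solvable ones in perturbative regimes; see \cite{AKQ,QS,DZ}.

We borrow several ideas. Lemma \ref{lem:ibp}, including the cancellation after the first meeting time, is due to Gu and Quastel \cite{GQ}, who apply it as the mollification is removed. Theorem \ref{thm:hom} is a ratio limit theorem in the spirit of Kesten \cite{Kes} and of Garban, Pete and Schramm \cite{GPS}. Finding many good scales around every point is a standard device in random geometry; see \cite{GM}. Our use of Ehrhard's inequality is close to that in \cite{PV}. Section \ref{sec:limit} relies on the Brownian scattering transform of \cite{MQR,QR}. Identifying a limit by testing it against Brownian data goes back to Vir\'ag \cite{Vir}, and the strategy of making an error $o(\delta)$ on each time slab of width $\delta$ is used by Dauvergne and Zhang \cite{DZ}. Their characterization theorem is the last step of our proof.

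\subsection{Organization}

Section \ref{sec:transfer} introduces and bounds the momentum transfer. Section \ref{sec:est} derives tightness and coalescence estimates. Section \ref{sec:hom}, the core of the paper, proves the homogenization theorem. Section \ref{sec:limit} identifies the scaling limit and proves the results above. A multiscale regularity estimate is deferred to Appendix \ref{app}.

\section{The Momentum Transfer}\label{sec:transfer}

In this section we derive the integration by parts formula and bound the quantity which appears in it. We absorb $\beta$ into $\rho$. By Brownian scaling we may assume that $\rho$ is supported in $[-\frac12,\frac12]$. Constants $c,C>0$ may depend on $\rho$ and change from line to line. The \emph{free energy} of a set of paths is the logarithm of its total weight. We write $\mathbf P(E)=\E\<\one_E\>$.

We use three standard facts.

\smallskip\noindent
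(F1) The field $F$ is continuous, and $Z$ satisfies the Chapman--Kolmogorov equation. The law of $F$ is invariant under translations, reflections of time or space, and shears $(s,x)\mapsto(s,x+\theta s)$. By Gaussian concentration, $\sup|F|$ over a compact subset of $\{s<t\}$ has a Gaussian tail.

\smallskip\noindent
(F2) Take two independent polymers with the same target, possibly both conditioned to stay in the same region. Exchanging them after their first meeting preserves their joint law, since it preserves the Brownian law and the total energy. The same switching argument \cite{KM} shows that polymers are stochastically increasing in their endpoints, and that $\log Z_J(x',y)-\log Z_J(x,y)$ is non-decreasing in $y$ for $x<x'$.

\smallskip\noindent
(F3) Free energies, and suprema of them, are convex in the noise. Let $Y$ be such a variable, let $\mathsf T$ be an intersection of sublevel sets of others, and let $\mathsf N$ be the normal distribution function. Ehrhard's inequality \cite{Ehr} says that $y\mapsto\mathsf N^{-1}(\P(Y\le y,\mathsf T))$ is concave. In particular,
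\begin{equation}\label{eq:ehr}
y\mapsto\P(Y\le y,\mathsf T)\text{ is concave on }[y_0,\infty)\quad\text{if }\P(Y\le y_0,\mathsf T)\ge\tfrac12.
\end{equation}
The same holds conditionally on the noise in any fixed region.

\begin{defin}[Forks]
A fork is a pair of independent polymers $X^1,X^2$ on $[0,t]$, from sources $x_1\le x_2$ to a common target. Let $F_1,F_2$ be the corresponding values of $F$, let $R=X^2-X^1$, and let $\tau$ be the first zero of $R$. The momentum transfer is the measure
\[\m(ds)=|Q'(R_s)|\one_{s<\tau}\,ds.\]
We write $|\m|$ for its total mass and $\m(\phi)=\int\phi\,d\m$.
\end{defin}

\begin{lem}[\cite{GQ}]\label{lem:ibp}
Let $G_j=\log\int e^{H}d\nu_j$ for finitely many deterministic finite measures $\nu_j$ on paths. For continuous $\phi$, let $\partial_\phi G_j=\frac{d}{da}\big|_{a=0}\log\int e^{H(X+a\phi)}\nu_j(dX)$. If $\Psi$ and $\nabla\Psi$ grow at most exponentially, then
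\[\E[\Psi(G)\,\partial_\phi G_j]=\sum_{l\ne j}\E\Big[\partial_l\Psi(G)\Big\<\int\phi(s)Q'(X^j_s-X^l_s)ds\Big\>\Big].\]
For a fork, conditioned as in \textup{(F2)} or not, $\<\int\phi\, Q'(X^1-X^2)ds\>=\<\m(\phi)\>$.
\end{lem}
\begin{proof}
We have $\partial_\phi G_j=\<H'(X^j)\>$, where $H'$ is Gaussian and $\E H'(X)H(\tilde X)=\int\phi\, Q'(X-\tilde X)ds$. Gaussian integration by parts gives three terms. The one from the Gibbs weight vanishes because $Q'(0)=0$. The one from the normalization vanishes because $Q'$ is odd and two replicas are exchangeable. The third is the stated sum, whose term $l=j$ vanishes for the same reason. For a fork, (F2) cancels the times after $\tau$, and before $\tau$ we have $Q'(X^1-X^2)=|Q'(R)|$.
\end{proof}

On a time interval of bounded length, the disorder can be removed at a bounded cost.

\begin{lem}\label{lem:comp}
Consider a fork, an interval $J\subset[0,t]$ with $|J|\le4$, and $\Theta=e^{\lambda(F_2-F_1)}$ with $|\lambda|\le2$. Let $\E_J$ average over the noise in $J$, and let $\<\cdot\>^\circ$ be the Gibbs expectation with $H_J$ deleted. Then for every path functional $\Psi\ge0$,
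\[c\,\E_J[\Theta]\<\Psi\>^\circ\le\E_J[\Theta\<\Psi\>]\le C\,\E_J[\Theta]\<\Psi\>^\circ.\]
\end{lem}
\begin{proof}
The middle term is $\<\Psi\,\mathsf d\>^\circ$, where $\mathsf d$ is proportional to $\E_J[\Theta e^{H_J(X^1)+H_J(X^2)-F_1-F_2}]$. The Cameron--Martin shift which removes $e^{H_J(X^1)+H_J(X^2)}$ changes every energy by at most $8Q(0)$. So $\mathsf d$ is constant up to a bounded factor, and $\Psi=1$ identifies the constant.
\end{proof}

\begin{prop}\label{prop:m}
Uniformly over forks, and with $\Theta$ as above,
\[\E[\Theta\<|\m|\>]\le C\,\E\Theta,\qquad \E\<|\m|^2\>\le C.\]
Moreover, $\mathbf P\big(1<\tau\le t-3,\ \m([\tau-1,\tau])<c_0\big)\to0$ uniformly as $c_0\to0$.
\end{prop}
\begin{proof}
We first show that a close approach is never much more likely than a meeting. Take two Brownian motions on $[0,4]$, started at distance $a>0$, each weighted by the same function of its endpoint. Completing the square shows that $R_4=b$ has law proportional to $e^{ab/8}\pi(db)$, where $\pi$ is the law of the difference of two i.i.d.\ variables. Cauchy--Schwarz over unit intervals gives $\pi([j,j+1])\le6\pi([-1,0])$. Since $b\le0$ forces a meeting, any event $E$ concerning $R$ satisfies
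\begin{equation}\label{eq:ratio}
\frac{P(E)}{P(\tau\le4)}\le6\sum_{j\in\mathbb Z}\ \sup_{b\in[j,j+1]}e^{a(b+1)/8}P_{a,b}(E),
\end{equation}
where $P_{a,b}$ is the law of a bridge of variance $2$. Suppose $E\subset\{\min_{[1,2]}|R|\le1\}$. The Markov property at the first time in $[1,2]$ at which $|R|\le1$ gives
\[P_{a,b}(E)\le C\exp\Big(\frac{(a-b)^2}{16}-\frac{(a-1)_+^2}{8}-\frac{(|b|-1)_+^2}{12}\Big).\]
The summand in \eqref{eq:ratio} is therefore at most $Ce^{-c(a^2+j^2)}$, and the ratio is bounded. For $E=\{1<\tau\le2,\ \m([1,\tau])<c_0\}$, the ratio tends to zero with $c_0$, uniformly in $a$. Indeed $Q''(0)<0$, so $\m([1,\tau])>0$ almost surely on $\{1<\tau\le2\}$, and $P_{a,b}(E)\to0$ locally uniformly in $(a,b)$.

Now apply Lemma \ref{lem:comp} on $[s,s+4]$. For $\Psi\ge0$ depending on the paths up to time $s$,
\[\E\big[\Theta\<\Psi\,\m([s+1,s+2])\>\big]\le C\,\E\big[\Theta\<\Psi\one_{s<\tau\le s+4}\>\big].\]
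Sum over integers $s$. The times which are not covered have bounded total length. Taking $\Psi=1$ gives the first bound. Taking $\Theta=1$ and $\Psi=\m([0,s])+C$ gives the second. The last claim follows in the same way from the second choice of $E$.
\end{proof}

\section{Estimates at the KPZ Scale}\label{sec:est}

We now turn these bounds into control of the free energy and of the paths. Throughout, $\e_t(u)$ denotes a quantity of the form $C\exp(-cu\min(u,t^{1/6}))$.

\begin{lem}\label{lem:inc}
For $|\lambda|\le2$ we have $\E e^{\lambda(F_J(x',y)-F_J(x,y))}\le e^{C\lambda^2|x-x'|}$, and likewise in $y$. For $|J|\ge1$ and $1\le t\le2|J|$, the variable
\[\Omega=\sup_{x,y}\frac{|F_J(t^{2/3}x,t^{2/3}y)-F_J(0,0)|}{t^{1/3}(1+|x|+|y|)^{2/3}}\]
satisfies $\P(\Omega>u)\le\e_t(u)$. We call $t$ the scale of $\Omega$.
\end{lem}
\begin{proof}
Moving a source is the operation $\partial_\phi$, with $\phi$ decreasing linearly from $1$ to $0$. By Lemma \ref{lem:ibp} and Proposition \ref{prop:m},
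\begin{equation}\label{eq:gron}
\partial_{x_2}\E\Theta=\lambda^2\,\E[\Theta\<\m(\phi)\>]\le C\lambda^2\,\E\Theta.
\end{equation}
This proves the first claim.

Next, the oscillation of $F$ over unit changes of its four arguments has an exponential tail. For short intervals this is (F1). For $T\ge4$, $s'\in[-1,0]$, $t'\in[T,T+1]$ and $|x|,|y|\le1$, write
\[e^{F(s',x;t',y)-F(1,0;T-1,0)}=\iint e^{F(s',x;1,z)+Y(z,z')+F(T-1,z';t',y)}\mu(dz,dz').\]
Here $Y$ is an increment of $F_{[1,T-1]}$, so $\E e^{\pm Y}\le e^{C(|z|+|z'|)}$. The Gaussian probability measure $\mu$ has density at most $Ce^{-c(z^2+z'^2)}$. The two outer terms are at most $S(1+|z|+|z'|)^{1/2}$ in absolute value, where $S$ has a Gaussian tail. The upper tail follows by taking the expectation of the integral of $e^Y$, and the lower tail by Jensen's inequality.

Finally, chain dyadically on a box of side $\ell\ge1$ down to unit scale, with threshold $cu\ell^{1/2}2^{-j/4}$ at the $j$th step. The oscillation exceeds $u\ell^{1/2}$ with probability at most $C\exp(-cu\min(u,\ell^{1/4}))$. Apply this with $\ell=2^it^{2/3}$ and $cu2^{i/6}$ in place of $u$, and sum over $i\ge0$.
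\end{proof}

\begin{lem}\label{lem:conf}
Let $t\ge2$ and $K\ge1$. With probability at least $1-\e_t(K^{4/3})$, the polymer from $(0,0)$ to $(t,0)$ gives mass at least $1-e^{-cK^2t^{1/3}}$ to the paths with
\[|X_s-X_{s'}|\le Kt^{1/6}(1+|s-s'|)^{1/2}\quad\text{for all }s,s'.\]
\end{lem}
\begin{proof}
We may assume that $K$ is large. For a dyadic interval $J$ of length $t2^{-j}\ge2$, set $d_j=Kt^{1/6}|J|^{1/2}$. Consider the variables $\Omega$ of scale $|J|$ for the two halves of $J$, recentered at the points of $|J|^{2/3}\mathbb Z\cap[-CKt^{2/3},CKt^{2/3}]$. By a union bound, with probability $1-\e_t(K^{4/3})$ they are all at most $c(K2^{j/6})^{4/3}$, for all $J$.

Suppose that the dyadic increments of the path at each level $i\le j$ are at most $d_i$. Given its values $x,y$ at the ends of $J$, its midpoint $z$ has a Gaussian law of variance $|J|/4$, reweighted by the factors $e^F$ of the two halves. The bounds on $\Omega$ show that $|z-\frac{x+y}2|>d_j/5$ has probability at most $Ce^{-cd_j^2/|J|}=Ce^{-cK^2t^{1/3}}$. Otherwise both new increments are at most $d_{j+1}$.

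On the last intervals, of length less than $2$, Lemma \ref{lem:comp} and Markov's inequality control deviations from the chord larger than $Kt^{1/6}$ in the same way. Sum over the $O(t)$ intervals, and replace $K$ by $K/C$.
\end{proof}

For $1\le s\le t$, the Chapman--Kolmogorov equation gives
\begin{equation}\label{eq:add}
|F(0,0;s+t,0)-F(0,0;s,0)-F(s,0;s+t,0)|\le C(1+\Omega+\Omega')^{3/2}s^{1/3},
\end{equation}
where $\Omega,\Omega'$ have scale $s$. The mean $\E F(0,0;t,0)$ is superadditive by Jensen's inequality, and so it has a linear growth rate $\mathsf f$. Summing \eqref{eq:add} over successive doublings gives $|\E F(0,0;t,0)-\mathsf ft|\le Ct^{1/3}$. From now on we subtract $\mathsf f|J|$ from $H_J$, so that $\mathsf f=0$.

\emph{At scale $n$} we measure time, space and free energy in units of $n$, $n^{2/3}$ and $n^{1/3}$. The mass of $\m$ is never rescaled. Let $\cL_n$ and $\hat\cL_n$ be $\log Z$ and $F$ in these units, so that
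\[\cL_n(s,x;t,y)=\hat\cL_n(s,x;t,y)-\frac{(x-y)^2}{2(t-s)}+o(1).\]
The \emph{range} of a path is $\sup X-\inf X$. At scale $n$, let $Y_J(d,r)$ be the supremum over $x,y$ of the free energy of the paths on $J$ from $x$ to $y$ which stay in $[-d,d]$ and have range at least $r$.

\begin{prop}\label{prop:tight}
The following hold.
\begin{enumerate}
\item For $n\ge2$, $\P\big(\sup_{|x|,|y|\le1}|\hat\cL_n(0,x;1,y)|>u^{3/2}\big)\le\e_n(u)$.
\item The fields $\cL_n$ are tight for locally uniform convergence as $n\to\infty$. For large $n$, the supremum of $|\hat\cL_n|$ over a fixed compact set has tail at most $Ce^{-cu^{2/3}}$.
\item For $2/n\le|J|\le1$, $d,u\ge1$ and $r\ge0$,
\[\P\big(Y_J(d,r)>u|J|^{1/3}-cr^2/|J|\big)\le Cd^2|J|^{-2}e^{-cu^{2/3}}.\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $K=u^{3/4}$. Restrict the polymers from $0$ to $0$ and from $5K$ to $5K$ to stay within $2K$ of their chords. The restricted free energies are i.i.d. By Lemmas \ref{lem:inc} and \ref{lem:conf}, outside an event of probability $\e_n(u)$ they are within $C$ of the unrestricted ones and within $CK^2$ of each other. Symmetrization gives concentration around the median, and hence around the mean, which is bounded. Lemma \ref{lem:inc} gives the supremum.

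(2) Chain using Lemma \ref{lem:inc} in space, \eqref{eq:add} and (1) in time, and the bound on unit oscillations in the proof of Lemma \ref{lem:inc}.

(3) Pass to scale $n|J|$ and take a union bound over pairs of unit intervals containing the endpoints. If $r^2\le Cu$ or $|x-y|\ge r/2$, use (1). Otherwise the path deviates from its chord by $r/4$. By monotonicity it suffices to bound the probability of this for the extreme endpoints, which is Lemma \ref{lem:conf} after a shear.
\end{proof}

By shear invariance and a union bound, (1) and (2) extend to all $x,y\in\R$ if $\hat\cL_n$ is divided by any positive power of $1+|x|+|y|$. We will use this without comment. We turn next to coalescence.

\begin{lem}\label{lem:coal}
For each $\delta>0$ there are $c_0,\kappa>0$ such that, for forks with $t$ large:
\begin{enumerate}
\item if $x_2-x_1\le t$, then $\mathbf P(\tau>1,\ \m([\tau-1,\tau])<c_0)\le\delta$;
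\item if $x_2-x_1\le\kappa t^{2/3}$, then $\mathbf P(\tau>\delta t)\le\delta$.
\end{enumerate}
Moreover, for large $n$ we have $\Var\,\hat\cL_n(0,0;1,0)\ge c$ and
\begin{equation}\label{eq:up}
\P(\hat\cL_n(0,0;1,0)>u)\ge ce^{-Cu^2},\qquad u\ge0.
\end{equation}
\end{lem}
\begin{proof}
(1) By Proposition \ref{prop:m}, only $\tau>t-3$ remains. Lemma \ref{lem:inc} at scale $1$ shows that $R_{t-4}$ is tight. Lemma \ref{lem:comp} then reduces the claim to a Brownian bridge from a bounded distance to zero, for which it is clear.

(2) Let $y$ be the target and $\phi(s)=s/t$. The function $W(y)=\log Z(x_2,y)-\log Z(x_1,y)$ is non-decreasing, and $\partial_yW-\partial_y(F_2-F_1)$ is deterministic. Lemma \ref{lem:ibp} gives
\[\E\<\m(\phi)\>=-\E[(F_1-\E F_1)\,\partial_yW].\]
The left side does not depend on $y$. Averaging over $y\in[0,t^{2/3}]$ gives
\[\E\<\m(\phi)\>\le t^{-2/3}\,\E\Big[\sup_y|F_1-\E F_1|\cdot\big(W(t^{2/3})-W(0)\big)\Big]\le C\sqrt\kappa.\]
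Combined with (1), applied with $\delta/2$, this proves (2).

For the last claims, expand \eqref{eq:gron} at $\lambda=0$ to get $\partial_{x_2}\E(F_2-F_1)^2=2\E\<\m(1-s/t)\>$. By (1), (2) and Lemma \ref{lem:conf}, the right side is at least $c$ when $(x_2-x_1)/t^{2/3}\in[\kappa_0/2,\kappa_0]$, for a small constant $\kappa_0$. This gives the variance bound. By (F3), $\hat\cL_n(0,0;1,0)$ has the law of a convex non-decreasing function of a standard normal variable. The variance bound and the bounded fourth moment force the derivative of this function to be at least $c$ at some bounded point. Convexity gives \eqref{eq:up}.
\end{proof}

\begin{lem}\label{lem:TV}
For $\delta>0$ and $s_0\in(0,\frac12)$ there is $\eta>0$ with the following property at large scales $n$. Fix $x,y$ and $\epsilon\le s_0/2$. With probability at least $1-\delta$, the polymers from $(\epsilon,x')$ to $(1-\epsilon,y')$ with $|x'-x|,|y'-y|\le\eta$, restricted to $[s_0,\frac12]$, are all within $\delta$ of each other in total variation.
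\end{lem}
\begin{proof}
It suffices to compare the laws of $(X_{s_0},X_{1/2})$. Fix a small $\delta'$. By Lemma \ref{lem:coal}(2), (F2) and time reversal, the nine laws with $x'-x,y'-y\in\{0,\pm\eta\}$ are within $\delta'^2$ of each other with high probability. Hence there are intervals $I,I'$, each of mass $1-O(\delta')$ for these nine laws, on which the monotone functions
\[\log\frac{Z_{[\epsilon,s_0]}(x+\eta,\cdot)}{Z_{[\epsilon,s_0]}(x-\eta,\cdot)}\quad\text{and}\quad\log\frac{Z_{[1/2,1-\epsilon]}(\cdot,y+\eta)}{Z_{[1/2,1-\epsilon]}(\cdot,y-\eta)}\]
oscillate by $O(\delta')$. By (F2), every intermediate law gives $I\times I'$ mass $1-O(\delta')$, and its log-density with respect to the central law oscillates by $O(\delta')$ there.
\end{proof}

\section{Homogenization of the Momentum Transfer}\label{sec:hom}

In this section a fork has fixed sources $(0,x_1),(0,x_2)$, with $x_1<x_2$, and target $(T,0)$, at scale $n$. We set $\phi(s)=1-s/T$.

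\begin{theorem}[Homogenization]\label{thm:hom}
There are deterministic $b_n\in[c,C]$ such that, for every fork and every fixed bounded Lipschitz function $\Phi_n$ of finitely many values $\hat\cL_n(0,z;T,0)$,
\[\lim_{n\to\infty}\E\big[\Phi_n\<\m(\phi)-b_n\phi(\tau)\>\big]=0.\]
\end{theorem}

We first describe the method. We reveal the noise outside smaller and smaller cells around the branching point. The conditional mean of the momentum transfer then evolves as a martingale, and so it eventually stops depending on the macroscopic noise inside the cell. At most scales, however, there is a fixed positive chance that the cell contains three favorable boxes which force the polymers into a standard fork. On that event the mean transfer is that of the standard fork. It must therefore have had this value all along.

Fix $A\ge1$ and a small $\delta>0$. In this section $C$ and $O(\cdot)$ may depend on $A$, on $\Phi_n$ and on the fork, but not on $\delta$. We choose the following parameters in order.
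\begin{itemize}
\item We take $c_0$ from Lemma \ref{lem:coal}(1).
\item We take $\kappa\le1$ and then $s_0=8^{-i}$ as follows. In a fork of duration in $[\frac12,1]$ with sources $\kappa$ apart, $\mathbf P(s_0<\tau\le\frac14)\ge1-\delta$. This is possible by Lemmas \ref{lem:coal} and \ref{lem:conf}.
\item We take $\eta\le\kappa/4$ from Lemma \ref{lem:TV}.
\item We take $L$ large, and then $\epsilon\le s_0/2$ small. We set $L_1=(1-\frac34\delta)L$ and $p=\exp(-\epsilon^{-7/9})$.
\end{itemize}
The limit $n\to\infty$ is always taken with these parameters, and the levels below, fixed.

\subsection{The Martingale}

Let $\cM$ be the unit mass at $(\tau,X_\tau^1)$. Restrict $\m$ to $\{s:\m([s,\tau])\le A\}$, and let $\cN$ be its image under $s\mapsto(s,\frac12(X^1_s+X^2_s))$. The measure $\Lambda=\cN+\cM$ has mass at most $A+1$. By Proposition \ref{prop:m}, the expected mass discarded from $\m$ is at most $C_0/A$, where $C_0$ depends only on $\rho$.

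Tile the plane by nested grids of \emph{cells}, where a cell of level $k$ has duration $8^{-k}$ and width $2L4^{-k}$. Shift all grids by a common independent vector, uniform in a cell of level $0$. The shift is included in all $\sigma$-fields below. Let $\cF_D$ be generated by the noise outside the cell $D$, and set
\[r_D=\frac{\E[\<\cN(D)\>\mid\cF_D]}{\E[\<\Lambda(D)\>\mid\cF_D]}\in[0,1],\]
with $0/0=0$. For a function $\chi$ of the noise, let $\chi^D$ be obtained by replacing the noise in $D$ by that of one fixed independent copy. A sequence $\chi_n$ is \emph{stable} in a bounded region if
\[\lim_{k\to\infty}\limsup_{n\to\infty}\E\max_D|\chi_n-\chi_n^D|=0,\]
where $D$ runs over the cells of level $k$ in that region. Stability is preserved by Lipschitz maps and by integrating out the noise in a disjoint region.

\begin{lem}\label{lem:stable}
The sequence $\Phi_n$ is stable in compact subsets of $(0,T)\times\R$. Let $E$ be an event concerning the positions of $X^i$ at times outside an interval $I$. Then $\min(1,-n^{-1/3}\log\<\one_E\>)$ is stable in bounded subsets of $I\times\R$, simultaneously for all such $E$.
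\end{lem}
\begin{proof}
Resampling a cell with time interval $J$ changes $\cL_{n,J}(x,y)$ by at most $\varrho(1+|x|+|y|)$. By Proposition \ref{prop:tight} and a union bound, we may take $\varrho=2^{-k/2}$ for all cells at once, with probability tending to one. By Lemma \ref{lem:conf}, $\<\exp(n^{1/3}\sup|X|)\>\le\exp(n^{1/3}K)$ for a tight $K\ge1$. Split the paths according to whether $\sup|X|\le K+2$. The new weight of $E$, divided by the old partition function, is then
\[e^{O(\varrho K)n^{1/3}}\big(\<\one_E\>+O(e^{-2n^{1/3}})\big).\]
Applying this to $E$ and to the whole path space proves both claims.
\end{proof}

\begin{lem}\label{lem:pure}
Every sequence of $n$ has a subsequence along which there are $\varepsilon_k\to0$ with the following property. Let $D$ run over the cells of level $k$ in a bounded region. Let $D'\subset D$ be a union of cells of a fixed level, and let $|\chi_D|\le1$ be stable in $D'$. Then
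\[\limsup_{n\to\infty}\Big|\E\sum_D\chi_D\<\cN(D')-r_D\Lambda(D')\>\Big|\le\varepsilon_k.\]
\end{lem}
\begin{proof}
Regard $\E\<\Lambda\>$ as a finite measure on pairs (noise, point $v$). Let $r_k=r_D$, where $D$ is the cell of level $k$ containing $v$. Then $r_k$ is a martingale with values in $[0,1]$, for the filtration which reveals this cell and the noise outside it. Choose the subsequence so that each $\|r_k\|_2^2$ converges. The limits increase in $k$ and are bounded, and so
\[\varepsilon_k:=(A+1)^{1/2}\sup_{k'>k}\lim_n\|r_{k'}-r_k\|_2\longrightarrow0.\]
On each cell $D''\subset D'$ of a high level $k'$, replace $\chi_D$ by $\E[\chi_D\mid\cF_{D''}]$. By stability, the error vanishes as $k'\to\infty$. What remains is the integral of $r_{k'}-r_k$ against a function bounded by one.
\end{proof}

\subsection{Regular Cells}

We work in the coordinates of a cell $D$ of level $k$. That is, we pass to scale $n'=n8^{-k}$ and translate so that $D=[0,1]\times[-L,L]$. Let $f_i(x)$ be the free energy from the $i$th source to $(0,x)$, and $g(x)$ that from $(1,x)$ to the target. We normalize the weights of each polymer so that $f_i(0)=g(0)=0$. By (F2), $w=f_2-f_1$ is non-decreasing. Set
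\[\omega=w(L_1+1)-w(-L_1-1).\]
Let $J_1=[0,\epsilon]$, $J_2=[\epsilon,1-\epsilon]$ and $J_3=[1-\epsilon,1]$. For $d\in\{L,2L,4L,\dots\}$ define
\begin{align*}
\mathsf B_d&=\big\{Y_{J_i}(d,0)>d\text{ for some }i\big\}\cup\big\{Y_{J_2}(d,\tfrac{\delta d}{20})>-d^{7/4}\big\},\\
\mathsf W_d&=\bigcup_{i=1,3}\Big(\big\{Y_{J_i}(d,0)>d/\epsilon\big\}\cup\big\{Y_{J_i}(d,\tfrac{\eta d}{16L})>-d^{7/4}\big\}\Big).
\end{align*}
Proposition \ref{prop:tight}(3) gives $\P(\mathsf B_d)\le e^{-2\sqrt d}$ for large $L$, uniformly in $\epsilon$. It also gives $\P(\mathsf W_d)\le Cd^2\epsilon^{-2}\exp(-c(\eta,L)d^{2/3}\epsilon^{-8/9})$, which is at most $p^{10}e^{-2\sqrt d}$ for small $\epsilon$.

\begin{defin}[Good Cells and Regular Points]
The cell $D$ is good if its time interval lies in $(0,T)$ and the following $\cF_D$-measurable conditions hold.
\begin{enumerate}
\item[(G1)] We have $f_i,g\le d^{5/3}$ on $[-d,d]$ for all $d\ge L$, and $f_i,g\ge-L^{5/3}$ on $[-L,L]$. The paths of either polymer which avoid $[0,1]\times[-L-1,L+1]$ have free energy at most $L^{5/3}$.
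\item[(G2)] For all $d$, $\P(\mathsf B_d\mid\cF_D)\le e^{-\sqrt d}$ and $\P(\mathsf W_d\mid\cF_D)\le p^5e^{-\sqrt d}$.
\end{enumerate}
A point of the support of $\Lambda$ is regular at level $k$ if its cell is good, its time lies in $[\delta,1-\delta]$, both paths stay in $[-L_1,L_1]$ during $[0,1]$, and $\m$ gives mass at least $c_0$ to the last microscopic unit of time before $\tau$.
\end{defin}

The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{prop:reg}
Let $\mathcal I_k$ be the set of points, with time at most $(1-\delta)T$ at scale $n$, which are not regular at level $k$. Every sequence of $n$ has a subsequence along which, for all large $m$,
\[\limsup_{n\to\infty}\frac1m\sum_{k\le m}\E\<\Lambda(\mathcal I_k)\>\le C\delta.\]
\end{prop}

Let $q_D$ be the conditional expectation, given $\cF_D$, of the $\Lambda$-mass of the regular points in $D$. We have no lower bound on $q_D$ or on $\omega$. We will show instead that $q_D$ is at most a multiple of $\omega$, while a standard fork appears with probability at least a multiple of $\min(1,\omega)$.

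\begin{lem}\label{lem:upper}
We have $q_D\le C_1\min(1,\omega)$, where $C_1$ does not depend on $k$, $D$ or large $n$.
\end{lem}
\begin{proof}
Assume that $D$ is good. Let $\psi(s)=\min(s,1-s)_+$. For $l\in[L_1,L_1+1]$, let $G_i(a,l)$ be the free energy of the paths of polymer $i$ with $|X|\le l$ during $[0,1]$, computed with the energy $H(X+a\psi)$. Let $\<\cdot\>_l$ be the Gibbs expectation conditioned on this restriction, at $a=0$.

The regular mass is at most a constant times $\m(\psi)$, and it vanishes unless both paths obey the restriction. During $[0,1]$, such paths see only the noise in $D$. So Lemma \ref{lem:ibp} applies conditionally on $\cF_D$, and
\[q_D\le C_1\E[\<\m(\psi)\>_l\mid\cF_D]=C_1\E[(G_2-G_1)\partial_aG_1\mid\cF_D]\le C_1\omega\,\E[|\partial_aG_1|\mid\cF_D].\]
The powers of $n'$ cancel in the middle identity. We also used $|G_2-G_1|\le\omega$, which holds because $w$ is monotone and $w(0)=0$.

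Substitute $X+a\psi$ for $X$. The Cameron--Martin formula gives $G_1(a,l)\le G_1(0,l+|a|)+CL|a|$ for small $a$. Hence $|\partial_aG_1(0,l)|\le CL+\partial_lG_1(0,l)$ for almost every $l$. After integrating in $l$, it remains to bound the conditional mean of $G_1(0,L_1+1)-G_1(0,L_1)$.

The first term has mean bounded above, by (G1) and Proposition \ref{prop:tight}. The second has median bounded below, by these and Lemma \ref{lem:conf}. Its mean is at least its median, by (F3) and Jensen's inequality. Finally, $q_D\le A+1$ always.
\end{proof}

\subsection{Planting a Fork}

Let $D$ be good and $\omega>0$. Cover $[-L_1-1,L_1+1]$ by intervals of length $\kappa/2$, and choose one on which $w$ increases the most. Let $z_1$ and $z_2=z_1+\kappa$ lie symmetrically around it, and let $z_3=z_1$. With $U_j=[z_j-\eta,z_j+\eta]$,
\[\omega':=\min\Big(1,\ \inf_{U_2}w-\sup_{U_1}w\Big)\ge\min\Big(1,\frac{\kappa\omega}{5L}\Big).\]
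The intervals $U_j$ lie in $\{|x|\le(1-\delta/2)L\}$. Let $\Box_j$ be the box with spatial side $[z_j-\eta/3,z_j+\eta/3]$, and with time side $J_1$ for $j=1,2$ and $J_3$ for $j=3$. Let $\cH$ be generated by the noise outside these three boxes. Define the \emph{margin}
\[\mu_D=-n'^{-1/3}\log\max_{i=1,2}\big\<\one\{X^i_\epsilon\notin U_i\text{ or }X^i_{1-\epsilon}\notin U_3\}\big\>.\]

\begin{lem}\label{lem:plant}
There is $\mathsf R\in\cH$ with $\P(\mathsf R\mid\cF_D)\ge1-\delta$ on which
\[\P\big(\mu_D\ge\omega'/3-o(1)\bigm|\cH\big)\ge p^3\omega'/2.\]
On $\mathsf R$, every polymer on $J_2$ from $U_1\cup U_2$ to $U_3$ stays in $[-L+1,L-1]$ with probability $1-o(1)$.
\end{lem}
\begin{proof}
Let $Y_j$ be the free energy of the paths which stay in $U_j$ during the time side of $\Box_j$, with both endpoints integrated. Given $\cH$, it depends only on the noise in $\Box_j$. Let $\mathsf T$ be the complement of $\bigcup_d\mathsf W_d$. Let $\mathsf R$ be the event that
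\begin{enumerate}
\item[(i)] $\P(\bigcup_d\mathsf B_d\mid\cH)<1$ and $\P(\mathsf T^c\mid\cH)\le p^4$;
\item[(ii)] $\P(Y_j>1\mid\cH)\le1/4$ for each $j$;
\item[(iii)] between any points of $U_1\cup U_2$ and $U_3$, the paths on $J_2$ which stay in $[-L+1,L-1]$ have free energy at least $-L$.
\end{enumerate}
Condition (i) is likely by (G2) and Markov's inequality. The other two involve only the noise in $D$, and are likely by Proposition \ref{prop:tight}. So $\P(\mathsf R\mid\cF_D)\ge1-\delta$, and we now work on $\mathsf R$.

By (i), the bounds whose failure defines $\mathsf B_d$ hold surely for the paths which do not feel the three boxes. This includes all paths on $J_2$. Define the \emph{size} of a path as the least $d\in\{L,2L,\dots\}$ with $\sup|X|\le d$. A path of size $d$ which visits some $U_j$ and leaves $[-L+1,L-1]$ has range at least $\delta d/20$. With (iii), this proves the last claim.

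\emph{Step 1: comparing routes.} A path has type $j\in\{1,2\}$ on $J_1$ if it stays in $U_j$, and type $3$ on $J_3$ if it stays in $U_3$. Otherwise it has type $0$ on that interval. Set $Y_0=0$. We claim that on $\mathsf T$, for either polymer,
\begin{equation}\label{eq:type}
\text{the paths of type $(j,j')$ have free energy at most }Y_j+Y_{j'}+L^2.
\end{equation}
Consider a path on $J_1$ or $J_3$ of type $0$ and size $d$. Either it does not feel the boxes, or its range is at least $\eta d/(16L)$. So between given endpoints, the paths of type $0$ in $[-d,d]$ have free energy at most $d+o(1)$.

By (G1), the paths of size at most $8L$ during $[0,1]$ thus contribute at most $Y_j+Y_{j'}+2(8L)^{5/3}+24L+o(1)$. A path of size $d>8L$ which visits $[-L-1,L+1]$ has range at least $d/12$ in one of the three intervals. These paths contribute at most $Y_j+Y_{j'}+2d^{5/3}+3d-d^{7/4}$. The remaining paths are covered by (G1). Summing over $d$ proves \eqref{eq:type}.

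Let $P_i^j$ be the free energy of type $(j,3)$ for polymer $i$, where $j=1,2$. By (G1) and (iii),
\begin{equation}\label{eq:route}
P_i^j\ge Y_j+Y_3-L^2,\qquad P_2^2-P_2^1\ge P_1^2-P_1^1+\omega'.
\end{equation}

\emph{Step 2: making two boxes favorable.} By \eqref{eq:up}, the free energy from $z_j$ to $z_j$ over a time $\epsilon$ exceeds $10L^2+2$ with probability at least $\exp(-CL^4\epsilon^{-2/3})$. This is much larger than $p^{1/2}$. By tightness we may assume a nearly equal bound for nearby endpoints, and we may also assume $\mathsf T$. Then the paths within $\eta/4$ of $z_j$ have free energy above $10L^2$. This last event depends only on the noise in $\Box_j$, and so
\begin{equation}\label{eq:high}
\P(Y_j>10L^2\mid\cH)\ge p^{1/2}.
\end{equation}
On $\mathsf T$ we have $Y_j\le2L/\epsilon$. By (i), (ii) and \eqref{eq:ehr}, it follows that
\[\P\big(6L^2<Y_j\le6L^2+1\bigm|\cH\big)\ge\frac{\epsilon p^{1/2}}{4L}\ge p.\]
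Now reveal the noise in $\Box_1$ and $\Box_3$. With probability at least $p^2-p^3\ge p^2/2$, both $Y_1$ and $Y_3$ lie in this interval and $\mathsf T^c$ has conditional probability at most $p$. Fix such an outcome.

\emph{Step 3: tuning the last box.} Now $P_1^1$ is fixed, and $V=P_1^2-P_1^1$ is convex in the noise in $\Box_2$. On $\mathsf T$, \eqref{eq:type} and \eqref{eq:route} give $|V-(Y_2-Y_1)|\le2L^2$. By (ii) and \eqref{eq:high},
\[\P(V\le-1,\mathsf T)\ge\tfrac12,\qquad \P(0<V\le2L/\epsilon,\ \mathsf T)\ge\tfrac12p^{1/2}.\]
The concavity \eqref{eq:ehr} therefore gives, however small $\omega'$ is,
\[\P\big(-\tfrac23\omega'<V\le-\tfrac13\omega',\ \mathsf T\big)\ge p\,\omega'.\]
On this event $P_1^1\ge P_1^2+\omega'/3$ and $P_2^2\ge P_2^1+\omega'/3$. Both $P_1^1$ and $P_2^2$ are at least $11L^2$. Since $Y_2\le8L^2+1$, every other type has free energy at most $9L^2+1$. Hence $\mu_D\ge\omega'/3-o(1)$.
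\end{proof}

We can now combine these results.

\begin{proof}[Proof of Theorem \ref{thm:hom}]
For a pair of paths in cell coordinates, let $\tilde\tau$ be their first meeting after time $s_0$. Set
\[\cM^*=\operatorname{sgn}(R_{s_0})\one_{\tilde\tau\le1/2},\qquad \cN^*=\cM^*\min\Big(A,\int_{s_0}^{\tilde\tau}|Q'(R)|\Big),\]
where the integral is taken in microscopic units. These are bounded functions of the paths on $[s_0,\frac12]$. In any fork, (F2) shows that the factor $\operatorname{sgn}(R_{s_0})$ may be replaced by $\one_{\tau>s_0}$ under $\<\cdot\>$.

The \emph{standard fork} runs from $(\epsilon,z_1),(\epsilon,z_2)$ to $(1-\epsilon,z_3)$. We take it in a noise $\tilde\xi$ which agrees with $\xi$ in $D$ and is independent of $\xi$ elsewhere, and we add this extra noise to $\cH$. Then $\tilde\xi$ is independent of $\cF_D$. Let $\bar\cM$ and $\bar\cN$ be the means of $\cM^*$ and $\cN^*$ for the standard fork. We have $\bar\cM\ge1-\delta$ and $0\le\bar\cN\le A$. The number $r^*=\bar\cN/(\bar\cN+\bar\cM)$ is deterministic, and depends neither on the cell of level $k$ nor on the original fork.

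Fix $q_0>0$, and let $D$ be a cell with $q_D\ge q_0$. Then $D$ is good, and $\omega'$ is bounded below uniformly in $n$. By Lemma \ref{lem:upper} there is $c_1>0$, independent of $k$ and $q_0$, with $c_1q_D\le p^3\omega'/2$. Define
\[\chi^0=\min\big(1,(8\mu_D/\omega'-1)_+\big),\qquad \chi=\frac{c_1q_D\,\chi^0}{\max\big(c_1q_D,\E[\chi^0\mid\cH]\big)}.\]
By Lemma \ref{lem:stable}, $\chi$ is stable in $D'=[s_0,\frac12]\times[-L,L]$. Moreover $\E[\chi\mid\cH]\le c_1q_D$, with equality on $\mathsf R$ by Lemma \ref{lem:plant}.

When $\chi>0$, the law of polymer $i$ on $J_2$ is, up to $o(1)$, a mixture of polymers from $U_i$ to $U_3$. Outside an event in $\cH$ of conditional probability $O(\delta)$, the following also hold. These polymers stay in $[-L+1,L-1]$ with probability $1-o(1)$ for both $\xi$ and $\tilde\xi$, so the two noises give the same laws up to $o(1)$. By Lemma \ref{lem:TV}, on $[s_0,\frac12]$ they are within $\delta$ of the $i$th polymer of the standard fork.

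Thus, when $\chi>0$, the quantities $\<\cN(D')\>$ and $\<\cM(D')\>$ differ from the $\cH$-measurable quantities $\<\cN^*\>$ and $\<\cM^*\>$ of the standard fork by at most an $\cH$-measurable error of conditional mean $O(\delta)+o(1)$. Conditioning first on $\cH$ gives
\[\E\big[\chi\<\cN(D')-r_D\Lambda(D')\>\bigm|\cF_D\big]=c_1q_D\big((\bar\cN+\bar\cM)(r^*-r_D)+O(\delta)\big)+o(1).\]
Apply Lemma \ref{lem:pure} with $\chi_D=\chi\operatorname{sgn}(r^*-r_D)\one_{q_D\ge q_0}$. Then let $q_0\to0$ and enlarge the bounded region, using Lemma \ref{lem:conf}. This yields
\[\limsup_{n\to\infty}\E\sum_Dq_D|r_D-r^*|\le C\varepsilon_k/c_1+C\delta.\]
By Proposition \ref{prop:reg}, along a further subsequence we can choose an arbitrarily large $k$ with $\E\<\Lambda(\mathcal I_k)\>\le C\delta$. For such $k$,
\[\limsup_{n\to\infty}\E\Big\<\int\phi\,|r_k-r^*|\,d\Lambda\Big\>\le C\delta.\]
Apply Lemma \ref{lem:pure} once more, with $D'=D$ and with $\chi_D$ proportional to $\Phi_n$ times the value of $\phi$ at the start of $D$. Times near $0$ carry little mass by Lemma \ref{lem:conf}, and near $T$ the weight $\phi$ is small. Since $1-r^*\ge1/(2A+2)$, we obtain
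\begin{equation}\label{eq:final}
\limsup_{n\to\infty}\big|\E[\Phi_n\<\cN(\phi)-b^*\phi(\tau)\>]\big|\le C\delta,\qquad b^*=\bar\cN/\bar\cM.
\end{equation}

Define $b_n=\E\<\m(\phi)\>/\E\<\phi(\tau)\>$ for the fork with sources $0,\kappa_0$ and $T=1$. By Proposition \ref{prop:m} and the proof of Lemma \ref{lem:coal}, the numerator and denominator lie in $[c,C]$. We may choose the parameters and the level $k$ for this fork and the given one simultaneously. Then \eqref{eq:final} with $\Phi_n=1$ shows that $b^*$ is close to $b_n$. Letting $\delta\to0$ and then $A\to\infty$ proves the theorem, as the initial sequence of $n$ was arbitrary.
\end{proof}

\section{Results on the Scaling Limit}\label{sec:limit}

In this section we identify the limit and prove the main results. Fix a subsequence along which $\cL_n\to\cL$ in law and $b_n\to b$. Write $\cL_{s,t}(x,y)=\cL(s,x;t,y)$, and let $\diamond$ denote max-plus composition, so that $f\diamond\cL_{s,t}(y)=\sup_x(f(x)+\cL_{s,t}(x,y))$. The limit has the following properties.

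\smallskip\noindent
(L1) It is continuous, has independent increments in time and the symmetries in (F1), and satisfies $\cL_{s,u}=\cL_{s,t}\diamond\cL_{t,u}$.

\smallskip\noindent
(L2) The supremum of $|\hat\cL_{0,t}|$ on a box of side $t^{2/3}$ exceeds $ut^{1/3}$ with probability at most $Ce^{-cu^{4/3}}$. Its spatial increments are sub-Gaussian with variance at most $C|x-x'|$.

\smallskip\noindent
(L3) Let $I,I'\subset[-\ell,\ell]$ be sets at distance at least $r\ge t^{2/3}$. The restrictions of $\cL_{0,t}$ to $\{y\in I,|x-y|\le r/10\}$ and $\{y\in I',|x-y|\le r/10\}$ are independent, up to a total variation error $C(1+\ell/r)\exp(-c(rt^{-2/3})^{4/3})$.

\smallskip
The first two follow from Lemma \ref{lem:inc} and Proposition \ref{prop:tight}. For (L3), apply Lemma \ref{lem:conf} to the vertical polymers at the points of $\frac r{20}\mathbb Z$. Monotonicity then confines the two families of polymers to regions with independent noise.

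\begin{prop}\label{prop:BM}
Let $B$ be an independent two-sided Brownian motion of variance $2b$. Then $B\diamond\cL_{0,t}$ has the same increments as $B$ in law.
\end{prop}
\begin{proof}
Fix distinct points $x_j$ and real $\lambda_j$ with $\sum\lambda_j=0$. For $\theta\in[0,1]$ set $\Phi_n=\exp\big(i\sum_j\lambda_j\hat\cL_n(0,\theta x_j;T,0)\big)$. Lemma \ref{lem:ibp} gives
\[\frac{d}{d\theta}\E\Phi_n=\sum_{j<l}\lambda_j\lambda_l|x_j-x_l|\,\E[\Phi_n\<\m_{jl}(\phi)\>],\]
where $\m_{jl}$ belongs to the fork with sources $\theta x_j,\theta x_l$. Let $n\to\infty$ and apply Theorem \ref{thm:hom}. Then let $T\to\infty$, so that $\phi(\tau)\to1$ by Lemma \ref{lem:coal}(2). Dominated convergence and Gr\"onwall's inequality show that $\E\Phi_n$ at $\theta=1$ tends to $\exp(b\sum_{j<l}\lambda_j\lambda_l|x_j-x_l|)$. This is the characteristic function of $B$.

By time reversal, the increments of $\cL(-T,0;0,\cdot)$ and of $\cL(-T,0;t,\cdot)$ both converge in law to those of $B$. Lemma \ref{lem:inc} makes the convergence locally uniform and gives a tight sublinear upper bound. So we may pass to the limit in $\cL_{-T,t}=\cL_{-T,0}\diamond\cL_{0,t}$.
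\end{proof}

Let $a=(2b^2)^{1/3}$ and replace $\cL$ by $a^{-1}\cL(s,\sqrt{2a}\,x;t,\sqrt{2a}\,y)$. The parabola becomes $-(x-y)^2/(t-s)$, and $B$ now has variance $2$. We will show that $\cL$ is the directed landscape. To do this, we prove that each term in the Fredholm expansion of the KPZ fixed point formula is a martingale for $\cL$.

\subsection{Determinantal Martingales}

Let $\mathsf B$ be the $\sigma$-finite law of $B$ plus a Lebesgue-distributed constant. Let $f\not\equiv-\infty$ be upper semicontinuous and compactly supported, which means that $f=-\infty$ outside some $[-\ell,\ell]$. For $\operatorname{Re}\alpha,\operatorname{Re}\gamma>0$ define
\[\nu_{\alpha,\gamma}(dB)=e^{\alpha B(-\ell)+\gamma B(\ell)-\ell(\alpha^2+\gamma^2)}\mathsf B(dB),\qquad \mathsf S_f(\alpha,\gamma)=\nu_{\alpha,\gamma}\big(\min(B-f)\le0\big).\]
This does not depend on $\ell$. For real parameters, with $\lambda=\alpha+\gamma$, Girsanov's theorem gives
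\begin{equation}\label{eq:S}
\mathsf S_f(\alpha,\gamma)=\lambda^{-1}\E\exp\Big(\lambda\sup_x\big(f(x)+B(x)-2\alpha x_--2\gamma x_+\big)\Big).
\end{equation}
For other $f$, we define $\mathsf S_f$ as the limit over the restrictions of $f$ to $[-\ell,\ell]$.

\begin{lem}\label{lem:eig}
For $\alpha,\gamma>0$ we have $\E\,\mathsf S_{f\diamond\cL_{0,t}}(\alpha,\gamma)=e^{t(\alpha^3+\gamma^3)/3}\,\mathsf S_f(\alpha,\gamma)$.
\end{lem}
\begin{proof}
By monotone convergence we may take $f$ compactly supported. By Proposition \ref{prop:BM} and time reversal, the map $B\mapsto\cL_{0,t}\diamond B$ preserves $\mathsf B$. In the definition of $\mathsf S_f$, replace $B$ by $-\cL_{0,t}\diamond B$. Integrating out the constant and applying Girsanov's theorem, we get
\[\mathsf S_f=\lambda^{-1}\E\Big[e^{\lambda\sup(f\diamond\cL_{0,t}+B_\ell)}\,e^{-\alpha I(-\ell)}\,e^{-\gamma I(\ell)}\Big],\]
where $B_\ell(x)=B(x)-2\alpha(x_-\wedge\ell)-2\gamma(x_+\wedge\ell)$ and $I=\cL_{0,t}\diamond B_\ell-B_\ell$. Since $I(x)\ge\cL_{0,t}(x,x)$, (L2) bounds all moments of the three factors. They are asymptotically independent as $\ell\to\infty$, by (L3) and the independence of Brownian increments. The law of the second has a limit depending only on $\alpha$, and that of the third a limit depending only on $\gamma$. By reflection,
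\[\E\,\mathsf S_{f\diamond\cL_{0,t}}(\alpha,\gamma)=e^{\varphi_t(\alpha)+\varphi_t(\gamma)}\mathsf S_f(\alpha,\gamma)\]
for a measurable function $\varphi_t$ which does not depend on $f$. By (L1), $\varphi_t$ is additive in $t$.

The definitions give $\mathsf S_{f+2\theta x}(\alpha,\gamma)=\mathsf S_f(\alpha+\theta,\gamma-\theta)$ and $\mathsf S_{f(\cdot+y)}=e^{y(\gamma^2-\alpha^2)}\mathsf S_f$. By shear invariance, $(f+2\theta x)\diamond\cL_{0,t}$ has the law of $y\mapsto f\diamond\cL_{0,t}(y+\theta t)+2\theta y+\theta^2t$. Substituting shows that $\varphi_t(\alpha)+\varphi_t(\gamma)-t(\alpha^3+\gamma^3)/3$ depends only on $\alpha+\gamma$. So $\varphi_t(\alpha)=t\alpha^3/3+c_t\alpha+c_t'$.

Take $f$ supported at $0$ with $f(0)=0$, and let $\alpha=\gamma\to0$ in \eqref{eq:S}. This gives $c_t'=0$ and $c_t=\E\sup(\cL_{0,t}(0,\cdot)+B)=O(t^{1/3})$. As $c_t$ is additive in $t$, it vanishes.
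\end{proof}

To treat determinants, we need to know that a randomly perturbed function has few near-maxima.

\begin{lem}\label{lem:near}
Let $h$ be continuous on $[-\ell,\ell]$, $\ell\ge1$, and let $S$ be a standard Brownian motion. Let $\cZ_z$ be the set where $h-S\ge\max(h-S)-z$. For $k\in\mathbb N$ and $0<\vartheta<1$, we have $\E|\cZ_z|^k\le C\ell^Cz^{2k-\vartheta}$, with $C=C(k,\vartheta)$.
\end{lem}
\begin{proof}
Add to $-S$ a tent of height $2z$ and half-width $z^2$ centered at $x$. Its Cameron--Martin norm is bounded. If $x\in\cZ_z$, then afterwards the leftmost maximizer $x_*$ is within $z^2$ of $x$, and the old $\cZ_z$ lies in the new $\cZ_{3z}$. So for $q>1$ and $k\ge0$, H\"older's inequality gives
\[\E|\cZ_z|^{k+1}\le C_q\int_{-\ell}^\ell\E\big[\one_{|x_*-x|\le z^2}|\cZ_{3z}|^{kq}\big]^{1/q}dx\le C_q\ell^{C}\big(z^2\,\E|\cZ_{3z}|^k\big)^{1/q}.\]
Induct on $k$, with $q$ close to $1$.
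\end{proof}

\begin{prop}\label{prop:det}
Let $f$ be compactly supported, $h_u=f\diamond\cL_{0,u}$, and $\mathsf M_u(\alpha,\gamma)=e^{-u(\alpha^3+\gamma^3)/3}\mathsf S_{h_u}(\alpha,\gamma)$. For any positive $\alpha_i,\gamma_j$, the process $\det[\mathsf M_u(\alpha_i,\gamma_j)]_{i,j\le k}$ is a martingale on $u>0$.
\end{prop}
\begin{proof}
The entries are continuous martingales with all moments, by Lemma \ref{lem:eig} and (L2). By It\^o's formula, the drift of a determinant is a combination of the drifts of its $2\times2$ minors. So we may take $k=2$. Let $h=h_u$ and $h'=h_{u+\delta}$, and write $\mathsf S_{ij}=\mathsf S_{h'}(\alpha_i,\gamma_j)$. It suffices to prove that
\begin{equation}\label{eq:cov}
\E\big|\mathrm{Cov}(\mathsf S_{11},\mathsf S_{22}\mid h)-\mathrm{Cov}(\mathsf S_{12},\mathsf S_{21}\mid h)\big|=o(\delta),
\end{equation}
locally uniformly in $u>0$.

Set $\theta=1/100$, $r=\delta^{2/3-\theta}$, $\epsilon=\delta^{1/3-2\theta}$ and $\ell=|\log\delta|^{2/3}$. Call a quantity negligible if it is smaller than every power of $\delta$. By (L2), outside an event of negligible probability the following hold on $[-\ell,\ell]$. The function $h$ oscillates by at most $\epsilon$ on intervals of length $r$. The maximizers defining $h'(y)$ lie within $r/10$ of $y$. Finally, $|h'-h|\le\epsilon$.

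By parabolic decay, the region $|x|>\ell$ contributes negligibly to \eqref{eq:S}. We may therefore replace $h'$ by its restriction $\bar h$ to $[-\ell,\ell]$, truncated to lie in $[h-\epsilon,h+\epsilon]$. Consider paths on $[-\ell-1,\ell+1]$, and let $\mathsf p(B)=\P(\bar h<B\mid h)$. The difference of covariances equals
\[\iint\Gamma\,d(\nu_{11}\otimes\nu_{22}-\nu_{12}\otimes\nu_{21}),\qquad\Gamma(B,\tilde B)=\mathsf p(B\wedge\tilde B)-\mathsf p(B)\mathsf p(\tilde B).\]
The kernel $\Gamma$ vanishes unless both $\min(B-h)$ and $\min(\tilde B-h)$, taken over $[-\ell,\ell]$, lie in $[-\epsilon,\epsilon]$. The mass of this set has bounded moments. Up to negligible mass, both $B\wedge\tilde B$ and $B\vee\tilde B$ oscillate by at most $\epsilon$ on intervals of length $r$.

Let $z$ be the first point at which $B=\tilde B$ and either $|z|\ge\ell$ or $B(z)\ge h(z)+4\epsilon$. If it exists, exchange the paths after $z$. This maps $\nu_{11}\otimes\nu_{22}$ to $\nu_{12}\otimes\nu_{21}$ and fixes $B\wedge\tilde B$. Neither path can touch $\bar h$ within distance $r$ of $z$. So by (L3), $\mathsf p(B)$ and $\mathsf p(\tilde B)$ each factor into a left and a right part, up to a negligible error. Hence the exchange preserves $\Gamma$ up to a negligible error, and these pairs cancel.

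Also by (L3), $\Gamma$ is negligible unless $\{B\le h+\epsilon\}$ and $\{\tilde B\le h+\epsilon\}$ are within distance $r$. Put $S=\frac12(B+\tilde B)$ and $\Delta=\frac12(B-\tilde B)$. Every remaining pair then satisfies:
\begin{itemize}
\item $|\min(S-h)|\le C\epsilon$;
\item all zeros of $\Delta$ lie in $\cZ_{C\epsilon}$, and $|\Delta|\le C\epsilon$ at some point of $\cZ_{C\epsilon}$.
\end{itemize}
Under either product measure, $S$ and $\Delta$ are independent standard Brownian motions with bounded drifts and exponentially weighted heights. Integrating over the height of $S$, the first condition gives a factor $\epsilon$, times a variable with bounded moments.

Cut $[-\ell,\ell]$ into intervals of length between $r/2$ and $r$, and let $N$ be the number which meet $\cZ_{C\epsilon}$. Then $N\le2|\cZ_{C'\epsilon}|/r$. By Lemma \ref{lem:near}, every $L^q$ norm of $N$ is at most $\delta^{-3\theta-o(1)}$. Up to negligible mass, $\Delta$ gains local time at most $\epsilon$ at zero in each interval. So the second condition implies that $|\Delta|\le C\epsilon$ at one of $N$ given points, and that $\Delta$ gains local time at most $N\epsilon$ in the unit interval on each side of that point. By L\'evy's identity for local time, this has mass at most $e^{C\ell}N\epsilon(CN\epsilon)^2$.

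The total is at most $\epsilon^4\delta^{-9\theta-o(1)}=\delta^{4/3-17\theta-o(1)}$, which proves \eqref{eq:cov}.
\end{proof}

\subsection{Proofs of the Main Results}

We need two known results. The first is the KPZ fixed point formula of \cite{MQR}, in the form given in \cite[Section 1.1]{QR}; its agreement with the landscape is \cite[Corollary 4.2]{NQR}. For compactly supported $h$, points $y_1<\dots<y_k$ and real $r_i$,
\begin{equation}\label{eq:MQR}
U_s(h):=\P\big(h\diamond\cD_{0,s}(y_i)\le r_i\text{ for all }i\big)=\det(I-\mathsf K)_{\bigoplus_iL^2(r_i,\infty)},
\end{equation}
where
\[\mathsf K_{ij}(z,z')=-e^{(y_j-y_i)\partial^2}(z,z')\one_{i<j}+\iint e^{\frac s3(\alpha^3+\gamma^3)-y_i\alpha^2+y_j\gamma^2-z\alpha-z'\gamma}\,\mathsf S_h(\alpha,\gamma)\frac{d\alpha\,d\gamma}{(2\pi\mathrm i)^2}.\]
We have written the Airy kernels of \cite{QR} as contour integrals, and both variables run upwards along the rays $k+1+e^{\pm\mathrm i\pi/3}\R_+$.

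The second is \cite[Theorem 1.2]{DZ}. Let $\mathcal K_{s,t}$, for rational $s\le t$, be random operators on the functions which are finite, with rational values, at finitely many rational points only. Assume that $\mathcal K_{s,t}f$ has the law of $f\diamond\cD_{s,t}$, that the operators are independent over disjoint time intervals, that they commute with adding constants, and that $g\le\mathcal K_{s,r}f$ implies $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$. Then there is a directed landscape $\cD$ with $\mathcal K_{s,t}f=f\diamond\cD_{s,t}$ for all such $f$ and $s<t$.

\begin{proof}[Proof of Theorem \ref{thm:DL}]
Fix $t>0$, and suppose that $h(x)\le M-x^2/(2t)$. Split $\mathsf S_h$ according to the least integer $\ell\ge1$ for which $B$ hits $h$ in $[-\ell,\ell]$. With $\zeta=|\alpha|+|\gamma|$ and $\lambda=\operatorname{Re}(\alpha+\gamma)$, this gives
\[|\mathsf S_h(\alpha,\gamma)|\le\frac C\lambda\sum_{\ell\ge1}\exp\Big(C\ell\zeta^2+\lambda M-\frac{\lambda(\ell-1)^2}{2t}\Big).\]
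So $\mathsf S_h$ is analytic. On the contours $\lambda\ge\zeta/2$, and there $|\mathsf S_h|\le C(M,t)e^{Ct\zeta^3}$ with an absolute constant in the exponent.

Hence there is an absolute $C_2$ such that, for $s\ge C_2t$, the double integral in $\mathsf K$ converges absolutely and is $O(e^{-(k+1)(z+z')})$. After multiplying $\mathsf K_{ij}(z,z')$ by $e^{iz-jz'}$, where $i,j$ are the indices, the whole kernel is $O(e^{-(z+z')/2})$. By Hadamard's inequality the Fredholm series converges uniformly over such $h$, and \eqref{eq:MQR} extends to them. By multilinearity, $U_{s+t-u}(h_u)$ is a series of contour integrals of minors of $\mathsf M_u$, with coefficients that do not depend on $u\le t$.

Fix $u_0\in(0,t)$. Work on the event that $\sup_x(h_{u_0}(x)+x^2/(2t))<M$, and stop when this supremum, which is continuous in $u$, reaches $M$. By Proposition \ref{prop:det}, the stopped minors have constant expectation for real parameters. By analyticity the same holds on the contours. Sum the series and let $M\to\infty$, using $0\le U\le1$. We get $\E U_s(h_t)=\E U_{s+t-u_0}(h_{u_0})$. Letting $u_0\to0$ and using (L2), we conclude that for an independent landscape $\cD$,
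\[f\diamond\cL_{0,t}\diamond\cD_{t,t+s}\overset{d}{=}f\diamond\cD_{0,t+s}\qquad\text{whenever }s\ge C_2t.\]
This extends by monotone limits to all upper semicontinuous $f$ which are bounded above.

We may now iterate, each time replacing $\cD$ by $\cL$ on a fraction $1/(1+C_2)$ of the remaining time. The remaining time tends to zero, and so $f\diamond\cL_{0,t}\overset d=f\diamond\cD_{0,t}$ for all $t$. By (L1), the operators $f\mapsto f\diamond\cL_{s,t}$ satisfy the other hypotheses of \cite[Theorem 1.2]{DZ}. By continuity, $\cL$ is a directed landscape.

By Proposition \ref{prop:tight}, variances converge along our subsequence. Thus $a_n/n^{1/3}\to a$ and $\ell_n/n^{2/3}\to\sqrt{2a}$, and the field in the theorem converges to $\cD$ along the subsequence. Every sequence has such a subsequence, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TW} and Corollary \ref{cor:end}]
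The variable $\cD(0,0;t,0)$ has the law of $t^{1/3}\mathrm{TW}_2$. Proposition \ref{prop:tight} gives convergence of moments, and hence $a_{tn}/a_n\to t^{1/3}$. With Lemma \ref{lem:coal}, it also gives $a_n\asymp n^{1/3}$.

By Lemma \ref{lem:inc}, the free endpoint satisfies $\<X_n^2\>\le Cn^{4/3}(1+\Omega)^{3/2}$. This gives tightness and uniform integrability. Laplace's method and Theorem \ref{thm:DL} then show that the rescaled free energy converges to $\max_y\cD(0,0;1,y)$, and that the endpoint concentrates at $\mathcal T$. This maximum has the law of $2^{-2/3}\mathrm{TW}_1$ by \cite{Joh}.
\end{proof}

\appendix
\section{Regularity at Most Levels}\label{app}

In this appendix we prove Proposition \ref{prop:reg}. The branching point is atypical, so we show that \emph{every} point is regular at most levels.

We use the following counting bound. Consider at most $e^{Cm}$ sequences $(Y_k)_{k\le m}$ of non-negative variables with $\E e^{Y_k}\le C$. Suppose that in each sequence, the variables along any progression of step $j$ are independent. Then H\"older's inequality over the $j$ progressions and a union bound give
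\begin{equation}\label{eq:count}
\P\Big(\max\sum_{k\le m}Y_k>C'jm+ju\Big)\le e^{-u},
\end{equation}
where the maximum is over the sequences.

\begin{proof}[Proof of Proposition \ref{prop:reg}]
By Lemma \ref{lem:conf} we may restrict to points in a fixed compact subset of $(0,T)\times\R$. By Lemma \ref{lem:coal}(1), the condition involving $c_0$ fails with probability at most $\delta+o(1)$. Call a point \emph{interior} at level $k$ if it lies in $[\delta,1-\delta]\times[-(1-\delta)L,(1-\delta)L]$ in the coordinates of its cell. Because of the random shift, this fails with probability at most $3\delta$.

\emph{Step 1: condition \textup{(G2)}.} Fix $d$ and a cell of level $m$. Let $Y_k=\sqrt d$ if this cell contains a point which is interior at level $k$ and its ancestor $D$ of level $k$ fails (G2) at $d$. Otherwise let $Y_k=0$. By Markov's inequality, failure has probability at most $2e^{-\sqrt d}$. It depends only on the noise in $([0,1]\times[-2d,2d])\setminus D$. For interior levels, these regions are disjoint along progressions of step $j=O(\log(d/\delta))$. By \eqref{eq:count}, the largest fraction of failing interior levels has mean at most
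\[C\sum_{d=L,2L,4L,\dots}d^{-1/2}\log(d/\delta),\]
which is less than $\delta$ for large $L$.

\emph{Step 2: local constants.} For the other conditions, pass to a subsequence and a coupling in which $\cL_n\to\cL$ and $X^i\to\pi^i$ locally uniformly. By Lemma \ref{lem:conf}, the paths $\pi^i$ are $\frac12$-H\"older. By Laplace's method they are geodesics, meaning that $\cL$ is additive along them. Limits of points in the support of $\Lambda$ lie on both.

For a point $v$, use coordinates centered at $v$ with the units of level $j$, and set
\[\Xi_j=1+\sup\frac{|\hat\cL(s,x;t,y)|}{(1+|x|+|y|)^{1/2}},\qquad\bar\Xi_k=\sup_j2^{-|j-k|/4}\,\Xi_j.\]
The first supremum is over all $x,y$, and over $s<t$ of the same sign with $|s|,|t|,t-s\in[\frac18,64]$. Proposition \ref{prop:tight} gives $\E\exp(\Xi_j^{1/2})\le C$. Along progressions of step $5$, these variables involve disjoint time intervals. The same is true if the time windows are slightly enlarged, which lets us replace $v$ by a nearby point of a grid of mesh $8^{-m-3}$.

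By \eqref{eq:count} and the Borel--Cantelli lemma, almost surely $\sum_{j\le m}\Xi_j^{1/2}\le Cm$ for all large $m$ and all $v$. The same then holds for $\bar\Xi$. In particular $\bar\Xi_k\le Ck^2$ for large $k$, and $\bar\Xi_k\le C\delta^{-2}$ for all but $\delta m$ of the levels $k\le m$.

\emph{Step 3: geodesics.} Fix $\vartheta\in[1,8]$, and let $s_j$ be the time $\vartheta8^{-j}$ before $v$. We consider only $j\ge j_0$, where $j_0$ is fixed so that these times stay away from zero. Take a geodesic from a source to $(s_k,x)$, where $k$ is large and $|x|\le4^k$ in the units of level $k$. Alternatively, take $\pi^i$ up to a point $v$ on it, and put $x=0$. In the units of level $j$, let $z_j$ be its position at $s_j$, and $u_j$ its mean velocity on $[s_j,s_{j+1}]$. Additivity of $\cL$ at the times $s_{j-1},s_j,s_{j+1}$ gives the first of the inequalities
\[\big|u_j-\tfrac12u_{j-1}\big|^2\le C\,\Xi_j\big(1+|z_{j-1}|+|z_j|+|z_{j+1}|\big)^{1/2},\qquad|z_j|\le\tfrac14|z_{j+1}|+7|u_j|,\]
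and the second holds by definition. Let $S=\sup_j2^{-|j-k|/2}|z_j|$, which is finite for $\pi^i$ by H\"older continuity. As $u_{j_0}$ is bounded, iterating the first inequality gives, for large $k$,
\[|u_j|\le C2^{|j-k|/4}\,\bar\Xi_k^{1/2}(1+S)^{1/4}.\]
The second then gives $S\le|x|+C\bar\Xi_k^{1/2}(1+S)^{1/4}$. Therefore
\begin{equation}\label{eq:chain}
S\le C(|x|+\bar\Xi_k),\qquad|u_{k-1}|\le C\,\bar\Xi_k(1+|x|)^{1/4}.
\end{equation}
In particular, $\pi^i$ stays within $C\bar\Xi_k$ of $v$ during the unit of time before $v$, at level $k$.

\emph{Step 4: profiles.} Let $f$ be the free energy from the source, in the units of level $k$. Comparing with the path through $z_{k-1}$ and using \eqref{eq:chain}, we get $f(s_k,x)-f(s_k,x')\le C\bar\Xi_k^2(1+|x|)^{1/2}$ for $|x-x'|\le1$. Summing,
\[|f(s_k,x)-f(s_k,0)|\le C\,\bar\Xi_k^2(1+|x|)^{3/2},\qquad|x|\le4^k.\]
Apply this at level $k-1$ to the point $z_{k-1}$ of the geodesic to $(s_k,0)$. It gives $|f(s_k,0)-f(s_{k-1},0)|\le C\bar\Xi_k^{7/2}$. Sum over the finer levels $j>k$, where the unit of energy is $2^{k-j}$ and $\bar\Xi_j\le2^{(j-k)/4}\bar\Xi_k$. We get $|f(v)-f(s_k,0)|\le C\bar\Xi_k^{7/2}$. All of this also applies after $v$, with the target in place of the source.

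So there is $K=K(\delta)$, independent of $L$, for which the following hold at each large level $k$ with $\bar\Xi_k\le C\delta^{-2}$. Both geodesics stay within $K$ of $v$ for a unit of time on each side. For $\delta/2\le|s|\le1$ and $|x|\le4^k$, the profiles at $(s,x)$ differ from their values at $v$ by at most $K(1+|x|)^{3/2}$. Finally, the total free energy of each polymer is the sum of its two profiles at $v$.

For fixed $m$, these bounds hold for large $n$ with $2K$ in place of $K$. For $|x|>4^k$, the upper bound on the profiles holds for large $k$ because their suprema are tight at scale $n$, and hence $O(2^k)$ at level $k$. If $L$ is large in terms of $K$ and $\delta$, then at interior levels we obtain (G1) and the confinement of both paths to $[-L_1,L_1]$. Since $\Lambda$ has mass at most $A+1$, bounded convergence completes the proof.
\end{proof}

\end{document}
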